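\documentclass[a4paper,11pt,oneside,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath, amssymb, amsthm, mathtools}
\usepackage{hyperref}
\usepackage[a4paper, margin=1in]{geometry}
\usepackage{enumitem}
\setlist[enumerate]{label=(\arabic*), ref=(\arabic*)}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\haus}{\mathcal{H}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Fn}{\mathcal{F}}
\newcommand{\Gn}{\mathcal{G}}
\newcommand{\Int}{\mathcal{I}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\eps}{\varepsilon}
\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
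\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title[Absence of hidden boundaries]{Absence of hidden boundaries in approximations of mean curvature flow starting from generic level sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the energies of the Allen--Cahn equation, of the minimizing movement scheme, and of the thresholding scheme converge to the perimeter of the limiting mean curvature flow, in every dimension and past all singularities.
The initial set may be any superlevel set of finite perimeter of a continuous function, apart from countably many levels which do not depend on the approximation.
Thus the energy convergence hypothesis of the conditional convergence theorems holds for generic two-phase initial data.
For the Allen--Cahn equation, the assumption that the initial energy converges can be replaced by Reifenberg flatness, so that the initial interface may have infinite area.
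\end{abstract}

\maketitle

\section{Introduction}
\label{sec:introduction}

The mean curvature flow (MCF) of the boundary of a set $E \subset \R^{n+1}$ is the gradient flow of the perimeter $P$.
To continue it past singularities, one usually approximates it by a simpler evolution which decreases an energy $\En^\eps$ close to $P$.
The three standard choices are the Allen--Cahn equation, the minimizing movement scheme of Almgren, Taylor, and Wang \cite{ATW93} and Luckhaus and Sturzenhecker \cite{LSt95}, and the thresholding scheme of Merriman, Bence, and Osher \cite{MBO94}.
Unless the level set flow fattens, the approximating phases converge to its interior $E(t)$, and lower semicontinuity gives
\begin{equation}
    \label{eq:intro_lsc}
    P(E(t)) \leq \liminf_{\eps \to 0} \En^\eps(t).
\end{equation}
This inequality can be strict if several sheets of the approximating interface merge in the limit.
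The lost area is called a \emph{hidden boundary}.
It is invisible to the phase $E(t)$, but it is present in the limit varifold, whose multiplicity is then larger than one.
For the Allen--Cahn equation, such interfaces do arise from initial data with several layers \cite{BS96}.

Whether hidden boundaries can develop from a single layer is a question as old as the convergence theory itself.
Ilmanen \cite{Ilm93} and Tonegawa \cite{Ton03} showed that the Allen--Cahn energy converges to an integral Brakke flow, and De Gennaro and Stuvard \cite{DGS26} recently obtained the analogous statement for minimizing movements when $n \leq 6$.
In both cases the multiplicity is left undetermined.
The convergence theorems in \cite{LSt95, LO16, LO20, LSi18} assume from the outset that the time integral of $\En^\eps$ converges to that of $P(E(t))$.
This \emph{energy convergence hypothesis} has been verified for mean convex initial data by De Philippis and Laux \cite{DPL20} and Chambolle and Novaga \cite{CN22} for minimizing movements, and by Fuchs and Laux \cite{FL24} for thresholding.

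In the present paper, we verify the hypothesis for all three approximations, with no curvature condition and no restriction on the dimension, for all but countably many members of any nested family of initial sets given by a continuous function.

\begin{theorem}
    \label{thm:intro}
    There exists $\delta_0 = \delta_0(n) > 0$ with the following property.
    Let $w_0 \geq 0$ be a continuous function on $\R^{n+1}$ with compact support, let $w$ be its level set flow, and put $E_s(t) = \{w(\cdot,t) > s\}$.
    Then the following hold for all but countably many $s \in (0,\max w_0)$.
    \begin{enumerate}
        \item \label{itm:intro_flat}
            If $E_s(0)$ is Reifenberg flat with constant $\delta_0$, then the normalized energy measure of the Allen--Cahn equation starting from $E_s(0)$ converges to $\haus^n\lfloor_{\partial^\ast E_s(t)}$ for a.e. $t > 0$.
        \item \label{itm:intro_finite}
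            If $E_s(0)$ has finite perimeter, then the energies of the minimizing movement scheme and of the thresholding scheme starting from $E_s(0)$ converge to $P(E_s(t))$ for a.e. $t > 0$.
            The same is true for the Allen--Cahn equation, provided that it is true at $t = 0$.
    \end{enumerate}
\end{theorem}

See Theorem~\ref{thm:main} for the full statement.
No subsequence is taken, and the exceptional set depends only on $w_0$.
It is as small as the set of levels which must be discarded in any case because of fattening.
In particular, for the remaining levels the Brakke flow produced by the Allen--Cahn equation has unit density, so that the partial regularity theorem of \cite{Bra78, KT14} applies to it.
Part~\ref{itm:intro_flat} covers every $C^1$ hypersurface, as well as hypersurfaces of infinite area, for which the initial energy diverges.

The closest earlier result is due to Evans and Spruck \cite{ES95}.
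For regular $w_0$, they proved that almost every level set of $w$ is a unit-density Brakke flow.
Their proof shows that no area is lost, on average over the levels, in their own regularization of the level set equation, and it rests on an $L^1$ estimate for the curvature of that regularization.
Ilmanen \cite{Ilm94} constructed a unit-density Brakke flow from every non-fattening initial set by restarting the elliptic regularization whenever a hidden boundary appears.
Antonini, De Rosa, Morini, and Stuvard \cite{ADMS26} have extended this construction to anisotropic flows.
Restarting removes hidden boundaries, but does not decide whether the original approximation creates them.
In $\R^3$, the multiplicity one theorem of Bamler and Kleiner \cite{BK23} gives much finer information on the limit flow, by methods specific to surfaces.
We stress that Theorem~\ref{thm:intro} concerns almost every time, and does not exclude tangent flows of higher multiplicity at individual singular points.
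We also do not know whether a hidden boundary can really form at an exceptional level when the initial hypersurface is smooth.

Let us describe the proof.
A hidden boundary could be created either in an initial layer or at a later singularity.
For well-prepared data of finite perimeter, the first possibility is excluded by lower semicontinuity.
In the setting of part~\ref{itm:intro_flat}, we exclude it by an idea of Motegi \cite{Mot26}, who used it to remove a decay assumption from the instability theorem of Stuvard and Tonegawa \cite{ST25}.
We follow the density ratio at scale $\sqrt{t}$ up to the first time at which it reaches $3/2$, and rescale this time to $1$.
Flatness forces the rescaled density to be close to an integer, which is a contradiction.
The errors committed at the individual scales need not be summable, and this is what allows infinite initial area.
For the sharp interface, short time regularity from Reifenberg flat sets is due to Hershkovits \cite{Her17}.

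To pass the singularities, we split the dissipated energy into an inward part and an outward part, and use the flows of two nearby levels as moving obstacles.
Any set lying between the obstacles at time $t$ can be carried backward in time while staying between them.
Its perimeter grows by at most the inward dissipation of the inner obstacle plus the outward dissipation of the outer one.
By an elementary theorem of Young, for all but countably many levels the obstacles can be chosen so that these two costs are almost those of the middle level.
Applied to the set $E_s(t)$ itself, this shows that the perimeter cannot decrease faster than the approximating energy.
The argument may be viewed as a finite-difference substitute for the estimate in \cite{ES95}.
It relies on the submodularity of the energies, as do \cite{DPL20, CN22, FL24}.

Section~\ref{sec:preliminaries} collects the definitions and the known results that we use, and Section~\ref{sec:main_result} contains the main theorem.
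We treat the initial layer in Section~\ref{sec:initial_layer}.
In Section~\ref{sec:obstacles} we prove a reverse perimeter inequality for all but countably many levels, and in Section~\ref{sec:dissipation} we bound the costs appearing in it by the dissipated energy.
These results are combined in Section~\ref{sec:proof}.

\section{Preliminaries}
\label{sec:preliminaries}

\subsection{Basic notation}

Let $n \geq 1$.
We write $U_r(x)$ for the open ball in $\R^{n+1}$ with center $x$ and radius $r$, and $U_r = U_r(0)$.
The Lebesgue measure, the perimeter, and the reduced boundary of a set $F$ are denoted by $\abs{F}$, $P(F)$, and $\partial^\ast F$; see \cite{Mag12}.
Inclusions involving sets of finite perimeter are understood up to null sets.
We write $F \Supset K$ if $F$ contains a neighborhood of the compact set $K$, and $F \Subset E$ if $F$ lies in a compact subset of the open set $E$.
A function $\Gn$ of sets is \emph{submodular} if
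\begin{equation*}
    \Gn(X \cup Y) + \Gn(X \cap Y) \leq \Gn(X) + \Gn(Y).
\end{equation*}
The perimeter has this property.
For real numbers we put $a \vee b = \max\{a,b\}$, $a \wedge b = \min\{a,b\}$, and $a_\pm = (\pm a) \vee 0$.
The letter $c$ denotes positive constants depending only on $n$.
Finally, for $x \in \R^{n+1}$ and $t > 0$,
\begin{equation*}
    \varrho_t(x) = (4\pi t)^{-n/2}e^{-\abs{x}^2/4t}, \qquad G_t(x) = (4\pi t)^{-(n+1)/2}e^{-\abs{x}^2/4t}.
\end{equation*}

\subsection{Level set flow}

Let $w_0 \geq 0$ be continuous with compact support.
Its level set flow $w$ is the unique viscosity solution of $\partial_t w = \abs{\nabla w}\operatorname{div}(\nabla w/\abs{\nabla w})$ with $w(\cdot,0) = w_0$; see \cite{CGG91, ES91}.
It is continuous on $\R^{n+1} \times [0,\infty)$, and $w(\cdot,t)$ vanishes outside a ball independent of $t$.
For $s > 0$, $t \geq 0$, and a compact interval $I \subset [0,\infty)$, set
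\begin{gather*}
    E_s(t) = \{w(\cdot,t) > s\}, \qquad K_s(t) = \{w(\cdot,t) \geq s\}, \\
    E_s(I) = \bigcap_{t \in I}E_s(t), \qquad K_s(I) = \bigcup_{t \in I}K_s(t).
\end{gather*}

\subsection{The three approximations}

Let $E \subset \R^{n+1}$ be a non-empty bounded open set, and let $d_E(x) = \dist(x,\R^{n+1} \setminus E) - \dist(x,E)$.
For $\eps > 0$, each approximation starting from $E$ provides a phase function $u^\eps(x,t) \in [-1,1]$ and a non-increasing energy $\En^\eps(t)$.

\emph{The Allen--Cahn equation.}
Let $W(u) = (1-u^2)^2/2$ and $\sigma = \int_{-1}^1\sqrt{2W} = 4/3$.
The function $u^\eps$ is the bounded solution of
\begin{equation}
    \label{eq:AC}
    \partial_t u^\eps = \Delta u^\eps - \eps^{-2}W'(u^\eps), \qquad u^\eps(\cdot,0) = \tanh(d_E/\eps).
\end{equation}
We put
\begin{equation*}
    e_\eps(v) = \frac{1}{\sigma}\biggl(\frac{\eps}{2}\abs{\nabla v}^2 + \frac{W(v)}{\eps}\biggr), \qquad \Fn_\eps(v) = \int e_\eps(v) \,dx,
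\end{equation*}
and define $\mu^\eps_t = e_\eps(u^\eps(\cdot,t))\,dx$ and $\En^\eps(t) = \mu^\eps_t(\R^{n+1})$.

\emph{Minimizing movements.}
Let $A_0 = E$, and let $A_{k+1}$ be any bounded set minimizing
\begin{equation}
    \label{eq:ATW}
    A \mapsto P(A) + \frac{1}{\eps}\int_{A \triangle A_k} \dist(x,\partial A_k) \,dx,
\end{equation}
represented by its points of density one.
If $A_k$ is empty, then so is $A_{k+1}$.
With $k(t) = \lfloor t/\eps \rfloor$, we put $u^\eps(\cdot,t) = 2\cdot\one_{A_{k(t)}} - 1$ and $\En^\eps(t) = P(A_{k(t)})$.

\emph{Thresholding.}
Let $A_0 = E$ and $A_{k+1} = \{G_\eps \ast \one_{A_k} > 1/2\}$.
We define $u^\eps$ as for minimizing movements, and put $\En^\eps(t) = P_\eps(A_{k(t)})$, where
\begin{equation*}
    P_\eps(A) = \sqrt{\frac{\pi}{\eps}}\int_A\int_{\R^{n+1} \setminus A} G_\eps(x-y) \,dydx.
\end{equation*}

In both discrete schemes, all the sets $A_k$ lie in the closed convex hull of $E$.
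The next theorem is contained in \cite{ESS92, BSS93} for the Allen--Cahn equation, in \cite{Cha04, CMP15} for minimizing movements, and in \cite{Eva93, BG95} for thresholding, together with the comparison principle for each approximation.

\begin{theorem}
    \label{thm:phases}
    Let $0 < s < \max w_0$ and $E = E_s(0)$.
    For each of the three approximations, as $\eps \to 0$, we have $u^\eps \to 1$ locally uniformly in $\{w > s\} \cap \{t > 0\}$ and $u^\eps \to -1$ locally uniformly in $\{w < s\} \cap \{t > 0\}$.
\end{theorem}

We also need the $\Gamma$-convergence of the energies, for which we refer to \cite{Mod87} and \cite{EO15}.

\begin{theorem}
    \label{thm:gamma}
    Let $\eps \to 0$ along a sequence.
    \begin{enumerate}
        \item If $\abs{v_\eps} \leq 1$ and $\Fn_\eps(v_\eps)$ is bounded, then a subsequence of $v_\eps$ converges in $L^1_\loc$ to $2\cdot\one_F - 1$ for some set $F$.
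            Along this subsequence, $\haus^n(\partial^\ast F \cap O) \leq \liminf\int_O e_\eps(v_\eps)\,dx$ for every open set $O$.
        \item If $F$ is a bounded open set with smooth boundary, then there are Lipschitz functions $v_\eps$ with $\abs{v_\eps} \leq 1$ and $\Fn_\eps(v_\eps) \to P(F)$ which equal $2\cdot\one_F - 1$ outside the $\sqrt{\eps}$-neighborhood of $\partial F$.
        \item If the sets $F_\eps$ lie in a fixed ball and $P_\eps(F_\eps)$ is bounded, then a subsequence converges in $L^1$ to a set $F$, and $P(F) \leq \liminf P_\eps(F_\eps)$ along this subsequence.
            Moreover, $P_\eps(F) \leq P(F)$ for every bounded set $F$ and every $\eps > 0$.
    \end{enumerate}
\end{theorem}

Theorems~\ref{thm:phases} and \ref{thm:gamma} imply that, for all three approximations starting from $E_s(0)$,
\begin{equation}
    \label{eq:lsc}
    P(E_s(t)) \leq \liminf_{\eps \to 0}\En^\eps(t) \qquad \text{whenever $t > 0$ and $\abs{\{w(\cdot,t) = s\}} = 0$.}
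\end{equation}

\subsection{The Allen--Cahn equation and Brakke flows}

We use the standard notion of Brakke flow \cite{Bra78, Ton19}, and identify a flow with its weight measures $\{\mu_t\}$.
In particular, for a.e. $t$, $\mu_t$ is the weight of an integral $n$-varifold whose mean curvature is locally square integrable and perpendicular to the tangent planes.
A sequence of Brakke flows with locally bounded mass has a subsequence which converges to a Brakke flow at every time \cite{Ilm94}.

\begin{theorem}[\cite{Ilm93, Ton03}]
    \label{thm:AC}
    Solutions of \eqref{eq:AC} have the following properties.
    \begin{enumerate}
        \item \label{itm:AC_gradient}
            $\eps\abs{\nabla u^\eps}^2/2 \leq W(u^\eps)/\eps$.
        \item \label{itm:AC_monotonicity}
            For $y \in \R^{n+1}$ and $\tau > 0$, the function $t \mapsto \int\varrho_{\tau-t}(x-y) \,d\mu^\eps_t(x)$ is non-increasing on $(0,\tau)$.
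        \item \label{itm:AC_limit}
            Let $\mu^j_t$ be the energy measures of solutions with parameters $\eps_j \to 0$ and possibly different initial sets.
            Suppose that $\sup_y\mu^j_t(U_1(y))$ is bounded uniformly in $j$ and locally uniformly in $t \in (0,\tau)$.
            Then there are a subsequence and a Brakke flow $\{\mu_t\}_{t \in (0,\tau)}$ such that $\mu^j_t \to \mu_t$ for every $t \in (0,\tau)$.
    \end{enumerate}
\end{theorem}

Brakke's local regularity theorem will be used in the following form.

\begin{theorem}[\cite{Bra78, KT14}]
    \label{thm:Brakke}
    Let $T$ be a hyperplane through the origin, and let $\{\mu^j_t\}_{t \in (0,2)}$ be Brakke flows with unit density for a.e. $t$.
    Suppose that they converge to a Brakke flow equal to $\haus^n\lfloor_T$ for a.e. $t$, and that the distance from $T$ tends to zero locally uniformly on their supports.
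    Then there is an open cylinder $C$ centered at the origin, with base parallel to $T$, such that for large $j$ the set $M_j = C \cap \spt\mu^j_1$ is a $C^1$ graph over the base and $\mu^j_1\lfloor_C \leq \haus^n\lfloor_{M_j}$.
\end{theorem}

We close this section by checking that no energy remains where $u^\eps$ is close to $\pm 1$.

\begin{lemma}
    \label{lem:decay}
    Let $u^\eps$ solve \eqref{eq:AC} with $E \subset U_R$, and let $t > 0$.
    \begin{enumerate}
        \item \label{itm:decay_local}
            If $r^2 \leq t$ and $\abs{u^\eps} \geq 3/4$ on $U_r(x) \times (t-r^2,t]$, then $e_\eps(u^\eps)(x,t) \leq c\eps^{-1}e^{-r/(c\eps)}$.
        \item \label{itm:decay_far}
            $\mu^\eps_t(\R^{n+1} \setminus U_{R+1}) \to 0$ as $\eps \to 0$.
        \item \label{itm:decay_level}
            If $E = E_s(0)$ and $D$ is a closed set disjoint from $\{w(\cdot,t) = s\}$, then $\mu^\eps_t(D) \to 0$ as $\eps \to 0$.
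    \end{enumerate}
\end{lemma}

\begin{proof}
    By Theorem~\ref{thm:AC}~\ref{itm:AC_gradient}, we have $e_\eps(u^\eps) \leq c\eps^{-1}v^2$, where $v = 1 - \abs{u^\eps}$.
    In \ref{itm:decay_local}, $v$ is a subsolution of $\partial_t - \Delta + \eps^{-2}$.
    The function
    \begin{equation*}
        (y,t') \mapsto e^{-(t'-t+r^2)/\eps^2} + \sum_{i=1}^{n+1}\frac{\cosh((y_i - x_i)/\eps)}{\cosh(r/(\eps\sqrt{n+1}))}
    \end{equation*}
    is annihilated by this operator and is at least $1$ on the parabolic boundary.
    Hence $v(x,t) \leq ce^{-r/(c\eps)}$.
    Next, $\tanh((R - x \cdot \nu)/\eps)$ is a static solution lying above $u^\eps(\cdot,0)$ for each unit vector $\nu$.
    Thus $1 + u^\eps \leq 2e^{2(R-\abs{x})/\eps}$, which gives \ref{itm:decay_far}.
    Finally, \ref{itm:decay_level} follows from \ref{itm:decay_local}, \ref{itm:decay_far}, and Theorem~\ref{thm:phases}.
\end{proof}

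\section{Main result}
\label{sec:main_result}

We use the following form of Reifenberg's condition.

\begin{definition}
    \label{def:flat}
    A non-empty bounded open set $E$ is \emph{$(\delta,R)$-flat} if, for every $x \in \partial E$ and $r \in (0,R]$, there is a unit vector $\nu$ such that
    \begin{equation*}
        \abs{d_E(y) - (y-x) \cdot \nu} \leq \delta r \qquad \text{for all $y \in U_r(x)$.}
    \end{equation*}
\end{definition}

\begin{assumption}
    \label{asm:initial}
    Let $\delta > 0$ and $0 < s < \max w_0$.
    We consider one of the three approximations starting from $E_s(0)$, and suppose that at least one of the following holds:
    \begin{enumerate}
        \item \label{itm:asm_flat}
            The approximation is the Allen--Cahn equation, and $E_s(0)$ is $(\delta,R)$-flat for some $R > 0$;
        \item \label{itm:asm_finite}
            $\limsup_{\eps \to 0}\En^\eps(0) \leq P(E_s(0)) < \infty$.
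    \end{enumerate}
\end{assumption}

\begin{remark}
    \label{rem:assumption}
    For the two discrete schemes, \ref{itm:asm_finite} holds as soon as $E_s(0)$ has finite perimeter.
    For the Allen--Cahn equation, it holds for instance when $\partial E_s(0)$ is smooth.
    Every bounded $C^1$ domain satisfies \ref{itm:asm_flat} for every $\delta$.
    Condition~\ref{itm:asm_flat} imposes no decay of the flatness as $r \to 0$, and it does not imply that the perimeter is finite.
\end{remark}

We can now state the result in full.

\begin{theorem}
    \label{thm:main}
    There exists $\delta_0 = \delta_0(n) > 0$ such that the following is true.
    For every continuous $w_0 \geq 0$ with compact support, there is a countable set $Z \subset (0,\infty)$, depending only on $w_0$, such that if $s \notin Z$ and Assumption~\ref{asm:initial} holds with $\delta = \delta_0$, then for a.e. $t > 0$:
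    \begin{enumerate}
        \item \label{itm:main_energy}
            $\lim_{\eps \to 0}\En^\eps(t) = P(E_s(t)) < \infty$;
        \item \label{itm:main_measure}
            In the case of the Allen--Cahn equation, $\mu^\eps_t \to \haus^n\lfloor_{\partial^\ast E_s(t)}$ as Radon measures.
    \end{enumerate}
\end{theorem}

Under Assumption~\ref{asm:initial}~\ref{itm:asm_finite}, the energies are uniformly bounded.
Hence dominated convergence gives $\int_0^\tau\En^\eps(t)\,dt \to \int_0^\tau P(E_s(t))\,dt$ for every $\tau > 0$, which is the energy convergence hypothesis.

\section{The initial layer}
\label{sec:initial_layer}

In this section, we show that the Allen--Cahn equation starting from a flat set has no hidden boundary for a short time.
Lemmas~\ref{lem:gap} and \ref{lem:first_exit} adapt \cite[Lemmas~7.2 and 7.3]{Mot26} to diffuse interfaces.
We first describe blow-ups of flat sets.

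\begin{lemma}
    \label{lem:blowup}
    Let $E_j$ be $(1/j,j)$-flat, and let $u^{j,\eps}$ solve \eqref{eq:AC} with $E = E_j$.
    After passing to a subsequence, $d_{E_j}$ converges locally uniformly to a function $d_\infty$ which is either affine with $\abs{\nabla d_\infty} = 1$, or identically $+\infty$, or identically $-\infty$.
    Moreover, every point of $\{d_\infty \neq 0\} \times (0,\infty)$ has a neighborhood $O$ such that, for some $j_0$,
    \begin{equation*}
        \lim_{\eps \to 0}\,\sup_{j \geq j_0}\,\sup_O\,\bigl(\abs{u^{j,\eps} - \sgn d_\infty} + e_\eps(u^{j,\eps})\bigr) = 0.
    \end{equation*}
\end{lemma}

\begin{proof}
    The functions $d_{E_j}$ are $1$-Lipschitz.
    If $d_{E_j}(0)$ is bounded, we apply Definition~\ref{def:flat} with $r = \sqrt{j}$ at a point of $\partial E_j$ nearest to the origin.
    This gives the first assertion.

    Let $B = U_r(z)$ be a ball with closure in $\{d_\infty > 0\}$.
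    For large $j$ we have $B \subset E_j$, and hence $d_{E_j} \geq d_B$.
    Thus $u^{j,\eps}$ lies above the solution starting from $B$.
    By Theorem~\ref{thm:phases}, the latter tends to $1$ locally uniformly in $\{\abs{x-z}^2 < r^2 - 2nt,\ t > 0\}$.
    As $B$ varies, these regions cover $\{d_\infty > 0\} \times (0,\infty)$.
    The set $\{d_\infty < 0\}$ is treated in the same way, using the symmetry $u \mapsto -u$.
    The estimate for the energy density now follows from Lemma~\ref{lem:decay}~\ref{itm:decay_local}.
\end{proof}

Integrality enters through the next lemma.

\begin{lemma}
    \label{lem:gap}
    Let $\{\mu_t\}_{t \in (0,\tau)}$ be a Brakke flow supported in a hyperplane $T$.
    Suppose that $\int\varrho_t(x-y) \,d\mu_t(x) \leq 3/2$ for all $y$ and $t$.
    Then, for a.e. $t$, either $\mu_t = 0$ or $\mu_t = \haus^n\lfloor_T$.
\end{lemma}

\begin{proof}
    For a.e. $t$, we have $\mu_t = \theta\haus^n\lfloor_T$ with $\theta$ integer valued, and the mean curvature is perpendicular to $T$.
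    Testing the first variation with vector fields tangent to $T$ shows that $\theta$ is constant.
    Taking $y \in T$ in the hypothesis gives $\theta \leq 3/2$.
\end{proof}

For a solution of \eqref{eq:AC}, define
\begin{equation*}
    f_\eps(t) = \sup_{y \in \R^{n+1}}\int\varrho_t(x-y) \,d\mu^\eps_t(x), \qquad t > 0.
\end{equation*}

\begin{lemma}
    \label{lem:first_exit}
    There exist $\delta_1, \tau_1 > 0$, depending only on $n$, such that if $E$ is $(\delta_1,R)$-flat, then $f_\eps(t) < 3/2$ for all $\eps > 0$ and $t \in (0,\tau_1R^2]$.
\end{lemma}

\begin{proof}
    By Theorem~\ref{thm:AC}~\ref{itm:AC_gradient}, we have $e_\eps(u^\eps) \leq c/\eps$, and therefore
    \begin{equation}
        \label{eq:f_small}
        f_\eps(t) \leq c\sqrt{t}/\eps.
    \end{equation}
    By interior parabolic estimates, $f_\eps$ is continuous on $(0,\infty)$.
    Hence, if $f_\eps$ ever reaches $3/2$, it does so at a first positive time.

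    Suppose that the lemma fails for $\delta_1 = 1/j$ and $\tau_1 = 1/j^2$, for every $j$.
    We rescale parabolically so that this first time becomes $1$, and then translate.
    This yields $(1/j,j)$-flat sets $E_j$ and parameters $\eps_j$ whose energy measures $\mu^j_t$ satisfy
    \begin{equation}
        \label{eq:first_exit}
        \sup_y\int\varrho_t(x-y) \,d\mu^j_t(x) \leq \frac{3}{2} \quad \text{for $t \in (0,1]$}, \qquad \int\varrho_1 \,d\mu^j_1 \geq \frac{5}{4}.
    \end{equation}
    By \eqref{eq:f_small}, $\eps_j$ is bounded.
    We may assume that $\eps_j \to \lambda \in [0,\infty)$ and that the conclusion of Lemma~\ref{lem:blowup} holds.

    Suppose first that $\lambda > 0$.
    The initial data converge locally uniformly to $\tanh(d_\infty/\lambda)$, which is a static solution.
    By parabolic estimates and the uniqueness of bounded solutions, $u^{j,\eps_j}(\cdot,1)$ converges to it in $C^1_\loc$.
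    The energy densities are uniformly bounded, so
    \begin{equation*}
        \int\varrho_1 \,d\mu^j_1 \to \int\varrho_1\,e_\lambda(\tanh(d_\infty/\lambda)) \,dx.
    \end{equation*}
    The right-hand side is at most $1$, since the integral of $\varrho_1$ over any hyperplane is at most $1$ and the one-dimensional profile has energy $1$.
    This contradicts \eqref{eq:first_exit}.

    Suppose now that $\lambda = 0$.
    The first inequality in \eqref{eq:first_exit} bounds $\sup_y\mu^j_t(U_1(y))$ locally uniformly in $t \in (0,1]$.
    By Theorem~\ref{thm:AC}~\ref{itm:AC_limit}, a subsequence converges to a Brakke flow $\{\mu_t\}_{t \in (0,1)}$.
    By Lemma~\ref{lem:blowup}, this flow is supported in $\{d_\infty = 0\}$, which is a hyperplane or empty.
    Lemma~\ref{lem:gap} provides $t \in (0,1)$ at which $\mu_t$ is either zero or a hyperplane of multiplicity one.
    Using Theorem~\ref{thm:AC}~\ref{itm:AC_monotonicity} with $\tau = 2$, we obtain
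    \begin{equation*}
        \frac{5}{4} \leq \limsup_{j \to \infty}\int\varrho_1 \,d\mu^j_1 \leq \lim_{j \to \infty}\int\varrho_{2-t} \,d\mu^j_t = \int\varrho_{2-t} \,d\mu_t \leq 1.
    \end{equation*}
    Here the passage to the limit is justified by the uniform bound on unit balls.
    This is again a contradiction.
\end{proof}

\begin{proposition}
    \label{prop:initial_layer}
    There exist $\delta_0, \tau_0 > 0$, depending only on $n$, with the following property.
    Let $E$ be $(\delta_0,R)$-flat and $t \in (0,\tau_0R^2]$.
    Then the Allen--Cahn energy satisfies $\limsup_{\eps \to 0}\En^\eps(t) < \infty$.
    Moreover, if $\eps_i \to 0$ and $u^{\eps_i}(\cdot,t) \to 2\cdot\one_F - 1$ in $L^1_\loc$, then $\limsup_{i \to \infty}\En^{\eps_i}(t) \leq P(F)$.
\end{proposition}

\begin{proof}
    We require $\delta_0 \leq \delta_1$ and $\tau_0 \leq \tau_1/2$.
    The energy bound then follows from Lemma~\ref{lem:first_exit} and Lemma~\ref{lem:decay}~\ref{itm:decay_far}.

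    Suppose that no choice of $\delta_0$ and $\tau_0$ gives the second assertion.
    After rescaling, we find for every large $j$ a $(1/j,j)$-flat set $E_j$ for which it fails at $t = 1$, with some limit set $F_j$.
    For each fixed $j$, we let $\eps \to 0$ along a suitable subsequence.
    Lemma~\ref{lem:first_exit}, Theorem~\ref{thm:AC}, and Lemma~\ref{lem:decay}~\ref{itm:decay_far} then give a Brakke flow $\{\mu^j_t\}_{t \in (0,2)}$ with
    \begin{equation}
        \label{eq:initial_layer}
        \sup_y\int\varrho_t(x-y) \,d\mu^j_t(x) \leq \frac{3}{2} \quad \text{for $t \in (0,2)$}, \qquad \mu^j_1(\R^{n+1}) > P(F_j).
    \end{equation}
    If $r^2 < t$ and $t' = (t+r^2)/2$, the monotonicity formula gives
    \begin{equation*}
        \int\varrho_{r^2}(x-y) \,d\mu^j_t(x) \leq \int\varrho_{t'}(x-y) \,d\mu^j_{t'}(x) \leq \frac{3}{2}.
    \end{equation*}
    Letting $r \to 0$, we see that $\mu^j_t$ has unit density for a.e. $t$.

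    By \eqref{eq:initial_layer}, there is a point of $\spt\mu^j_1$ in no neighborhood of which $\mu^j_1 \leq \haus^n\lfloor_{\partial^\ast F_j}$ holds.
    We translate this point to the origin and apply Lemma~\ref{lem:blowup}.
    Since $0 \in \spt\mu^j_1$, the set $T = \{d_\infty = 0\}$ is a hyperplane through the origin.
    Moreover, the distance from $T$ tends to zero locally uniformly on the supports of the flows.
    For each $t$, Theorem~\ref{thm:gamma} provides limit phases $F_j(t)$ with $\haus^n\lfloor_{\partial^\ast F_j(t)} \leq \mu^j_t$, where $F_j(1) = F_j$.
    By Lemma~\ref{lem:blowup}, they converge in $L^1_\loc$ to the half-space $\{d_\infty > 0\}$.
    Hence any subsequential limit of the flows $\{\mu^j_t\}$ is at least $\haus^n\lfloor_T$ at every time.
    By Lemma~\ref{lem:gap}, it equals $\haus^n\lfloor_T$ for a.e. $t$.

    We can therefore apply Theorem~\ref{thm:Brakke}.
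    For large $j$, the graph $M_j$ divides the cylinder $C$ into two components, and $\one_{F_j}$ is a.e. constant on each of them.
    The two constants differ, because $F_j$ converges to a half-space bounded by $T$.
    Thus $\haus^n\lfloor_{\partial^\ast F_j} = \haus^n\lfloor_{M_j} \geq \mu^j_1$ in $C$, contrary to the choice of the origin.
\end{proof}

\section{Moving obstacles}
\label{sec:obstacles}

This section does not involve the approximations, and uses only the continuity of $w$ and the boundedness of its support in space.
Let $\Int$ be the countable family of intervals $[a,b]$ with rational endpoints $0 < a < b$.
We measure how much perimeter it costs to push a set backward in time with a level set of $w$, either from the inside or from the outside.

\begin{definition}
    \label{def:cost}
    Let $s > 0$ and $I = [a,b] \in \Int$.
    \begin{enumerate}
        \item Let $\gamma^+(s,I) \in [0,\infty]$ be the infimum of all $\gamma \geq 0$ such that, for every bounded set $F \Supset K_s(b)$ of finite perimeter, there is a set $F'$ with
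            \begin{equation}
                \label{eq:push_plus}
                F \cup E_s(a) \subset F' \subset F \cup K_s(I), \qquad P(F') \leq P(F) + \gamma.
            \end{equation}
        \item Let $\gamma^-(s,I) \in [0,\infty]$ be the infimum of all $\gamma \geq 0$ such that, for every set $F \Subset E_s(b)$ of finite perimeter, there is a set $F'$ with
            \begin{equation}
                \label{eq:push_minus}
                F \cap E_s(I) \subset F' \subset F \cap K_s(a), \qquad P(F') \leq P(F) + \gamma.
            \end{equation}
        \item Let $\Gamma^\pm(s,I)$ be the supremum of $\sum_k\gamma^\pm(s,I_k)$ over all finite subdivisions of $I$ into intervals $I_k \in \Int$.
    \end{enumerate}
\end{definition}

We know nothing about the dependence of these costs on $s$.
The following fact about arbitrary functions, which goes back to Young \cite{You07}, will be enough.

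\begin{lemma}
    \label{lem:Young}
    Let $S \subset \R$, let $Y$ be a separable metric space, and let $\Psi \colon S \to Y$ be any map.
    Let $S'$ be the set of all $s \in S$ for which there are sequences $q_j < s < p_j$ in $S$, both converging to $s$, with $\Psi(p_j) \to \Psi(s)$ and $\Psi(q_j) \to \Psi(s)$.
    Then $S \setminus S'$ is countable.
\end{lemma}

\begin{proof}
    Fix a countable basis of $Y$.
    Suppose that no sequence $p_j$ exists for $s$.
    Then there are a basic open set $V \ni \Psi(s)$ and a rational number $r > s$ such that $s$ is the largest element of $\Psi^{-1}(V) \cap (-\infty,r)$.
    The pair $(V,r)$ determines $s$, so there are only countably many such $s$.
    The argument for $q_j$ is the same.
\end{proof}

\begin{proposition}
    \label{prop:reverse}
    There is a countable set $Z_0 \subset (0,\infty)$ such that, for all $s \in (0,\infty) \setminus Z_0$, $I = [a,b] \in \Int$, and $t \in (a,b]$,
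    \begin{equation}
        \label{eq:reverse}
        P(E_s(a)) \leq P(E_s(t)) + \Gamma^+(s,I) + \Gamma^-(s,I).
    \end{equation}
\end{proposition}

\begin{proof}
    Consider the map
    \begin{equation*}
        \Psi(s) = \bigl(\gamma^+(s,J),\gamma^-(s,J),\Gamma^+(s,J),\Gamma^-(s,J)\bigr)_{J \in \Int}.
    \end{equation*}
    It takes values in a countable product of copies of $[0,\infty]$, which is compact and metrizable.
    Let $S_1$ be the set obtained by applying Lemma~\ref{lem:Young} to $\Psi$ on $(0,\infty)$.
    Let $S_2 \subset S_1$ be the set obtained by applying it to the restriction of $\Psi$ to $S_1$.
    We let $Z_0$ consist of the complement of $S_2$, together with all $s$ such that $\abs{\{w(\cdot,a) = s\}} > 0$ for some rational $a > 0$.
    This set is countable.

    Fix $s \notin Z_0$, $I$, and $t$.
    We may assume that the right-hand side of \eqref{eq:reverse} is finite.
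    Let $\eta \in (0,s)$.
    Since $s \in S_2$, there are $p,q \in S_1$ such that $s - \eta < q < s < p < s + \eta$ and
    \begin{equation}
        \label{eq:reverse_1}
        \Gamma^+(p,I) \leq \Gamma^+(s,I) + \eta, \qquad \Gamma^-(q,I) \leq \Gamma^-(s,I) + \eta.
    \end{equation}
    Put $\theta = (p-s) \wedge (s-q)$.
    By uniform continuity, we can subdivide $I$ at rational points so that
    \begin{equation}
        \label{eq:reverse_2}
        \abs{w(x,t') - w(x,t'')} \leq \theta \quad \text{for all $x$, whenever $t'$ and $t''$ lie in the same subinterval.}
    \end{equation}
    Let $t_0$ be the smallest subdivision point with $t_0 \geq t$.
    Let $t_0 > t_1 > \dots > t_N = a$ be the subdivision points in $[a,t_0]$, and put $I_k = [t_k,t_{k-1}]$.
    Since $p,q \in S_1$, we can choose levels
    \begin{equation*}
        s - \eta < q_N < \dots < q_1 < q_0 = q, \qquad p = p_0 < p_1 < \dots < p_N < s + \eta,
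    \end{equation*}
    starting with $p_N$ and $q_N$, such that
    \begin{equation}
        \label{eq:reverse_3}
        \gamma^+(p_k,I_k) < \gamma^+(p,I_k) + \frac{\eta}{N}, \qquad \gamma^-(q_k,I_k) < \gamma^-(q,I_k) + \frac{\eta}{N}
    \end{equation}
    for $k = 1,\dots,N$.

    We now construct sets $F_0,\dots,F_N$ of finite perimeter satisfying
    \begin{equation}
        \label{eq:reverse_4}
        E_{p_k}(t_k) \subset F_k \subset K_{q_k}(t_k).
    \end{equation}
    By \eqref{eq:reverse_2}, we may take $F_0 = E_s(t)$.
    Suppose that $F_{k-1}$ has been constructed.
    Since $p_k > p_{k-1}$, we have $F_{k-1} \Supset K_{p_k}(t_{k-1})$.
    By \eqref{eq:push_plus} and \eqref{eq:reverse_3}, there is a set $F'$ with
    \begin{equation*}
        E_{p_k}(t_k) \subset F' \subset F_{k-1} \cup K_{p_k}(I_k), \qquad P(F') \leq P(F_{k-1}) + \gamma^+(p,I_k) + \frac{\eta}{N}.
    \end{equation*}
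    By \eqref{eq:reverse_2}, we have $K_{p_k}(I_k) \subset K_s(t_{k-1})$.
    Hence $F' \subset K_{q_{k-1}}(t_{k-1}) \Subset E_{q_k}(t_{k-1})$.
    By \eqref{eq:push_minus} and \eqref{eq:reverse_3}, there is a set $F_k$ with
    \begin{equation*}
        F' \cap E_{q_k}(I_k) \subset F_k \subset K_{q_k}(t_k), \qquad P(F_k) \leq P(F') + \gamma^-(q,I_k) + \frac{\eta}{N}.
    \end{equation*}
    Again by \eqref{eq:reverse_2}, we have $E_{p_k}(t_k) \subset E_{q_k}(I_k)$.
    Thus $F_k$ satisfies \eqref{eq:reverse_4}.

    Summing the perimeter inequalities and using \eqref{eq:reverse_1}, we obtain
    \begin{equation*}
        E_{s+\eta}(a) \subset F_N \subset K_{s-\eta}(a), \qquad P(F_N) \leq P(E_s(t)) + \Gamma^+(s,I) + \Gamma^-(s,I) + 4\eta.
    \end{equation*}
    Since $\abs{\{w(\cdot,a) = s\}} = 0$, these sets converge to $E_s(a)$ in $L^1$ as $\eta \to 0$.
    The lower semicontinuity of the perimeter gives \eqref{eq:reverse}.
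\end{proof}

\section{One-sided dissipation}
\label{sec:dissipation}

In this section, we show that each approximation dissipates at least $\Gamma^+ + \Gamma^-$.
It is essential that this holds with constant exactly one.
The two discrete schemes are handled by the following observation.

\begin{lemma}
    \label{lem:discrete}
    Let $\Gn$ be a finite submodular function on a family of sets closed under unions and intersections.
    Let $X_0,X_1,\dots$ be members of this family such that
    \begin{equation}
        \label{eq:descent}
        \Gn(X_{k+1}) \leq \Gn(Y) \qquad \text{whenever $X_k \cap X_{k+1} \subset Y \subset X_k \cup X_{k+1}$.}
    \end{equation}
    Define
    \begin{equation*}
        \lambda^+_k = \Gn(X_k \cup X_{k+1}) - \Gn(X_{k+1}), \qquad \lambda^-_k = \Gn(X_k \cap X_{k+1}) - \Gn(X_{k+1}).
    \end{equation*}
    Then the following hold:
    \begin{enumerate}
        \item \label{itm:discrete_sum}
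            $\lambda^\pm_k \geq 0$ and $\lambda^+_k + \lambda^-_k \leq \Gn(X_k) - \Gn(X_{k+1})$;
        \item \label{itm:discrete_plus}
            If $Y \supset X_{k+1}$, then $\Gn(Y \cup X_k) \leq \Gn(Y) + \lambda^+_k$;
        \item \label{itm:discrete_minus}
            If $Y \subset X_{k+1}$, then $\Gn(Y \cap X_k) \leq \Gn(Y) + \lambda^-_k$.
    \end{enumerate}
\end{lemma}

\begin{proof}
    Assertion~\ref{itm:discrete_sum} follows from \eqref{eq:descent} and submodularity.
    For \ref{itm:discrete_plus}, put $X = X_k \cup X_{k+1}$.
    Then $Y \cup X_k = Y \cup X$, and $Y \cap X$ is admissible in \eqref{eq:descent}.
    Hence
    \begin{equation*}
        \Gn(Y \cup X_k) \leq \Gn(Y) + \Gn(X) - \Gn(Y \cap X) \leq \Gn(Y) + \lambda^+_k.
    \end{equation*}
    Exchanging unions and intersections gives \ref{itm:discrete_minus}.
\end{proof}

For minimizing movements, we take $\Gn = P$ and $X_k = A_k$.
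A set $Y$ as in \eqref{eq:descent} satisfies $Y \triangle A_k \subset A_{k+1} \triangle A_k$.
Thus \eqref{eq:descent} follows from the minimality of $A_{k+1}$ in \eqref{eq:ATW}.

For thresholding, we use the two-step energy which is familiar from the theory of threshold networks \cite{GO80}.
For a pair of bounded sets, let
\begin{equation*}
    \Gn(A,B) = \frac{1}{2}\sqrt{\frac{\pi}{\eps}}\iint G_\eps(x-y)\abs{\one_A(x) - \one_B(y)} \,dxdy.
\end{equation*}
We regard $(A,B)$ as a subset of the disjoint union of two copies of $\R^{n+1}$.
The integrand is submodular in $(A,B)$ for each $(x,y)$, and hence so is $\Gn$.
Moreover, $\Gn$ is symmetric, and
\begin{equation}
    \label{eq:pair_linear}
    \Gn(A,B) = \frac{1}{2}\sqrt{\frac{\pi}{\eps}}\biggl(\abs{A} + \int_B(1 - 2G_\eps \ast \one_A) \,dx\biggr).
\end{equation}
Since convolution with $G_\eps$ is positive semidefinite, it follows that
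\begin{equation}
    \label{eq:pair_bound}
    \Gn(A,A) = P_\eps(A), \qquad \frac{P_\eps(A) + P_\eps(B)}{2} \leq \Gn(A,B).
\end{equation}
Put $A_{-1} = A_0$.
Let $X_k = (A_k,A_{k-1})$ for even $k$, and $X_k = (A_{k-1},A_k)$ for odd $k$.
Then $X_k$ and $X_{k+1}$ share the component $A_k$.
By \eqref{eq:pair_linear}, $A_{k+1}$ minimizes $\Gn(A_k,\cdot)$, and so \eqref{eq:descent} holds.
In particular, $\Gn(X_{k+1}) \leq P_\eps(A_k)$.
Together with \eqref{eq:pair_bound}, this gives $P_\eps(A_{k+1}) \leq P_\eps(A_k)$, and then $P_\eps(A_{k+1}) \leq \Gn(X_{k+1})$.

We define $\tilde{\En}^\eps(t) = \Gn(X_{k(t)})$ for the two discrete schemes, and $\tilde{\En}^\eps = \En^\eps$ for the Allen--Cahn equation.
In all three cases,
\begin{equation}
    \label{eq:modified}
    \text{$\tilde{\En}^\eps$ is non-increasing}, \qquad \En^\eps \leq \tilde{\En}^\eps, \qquad \tilde{\En}^\eps(0) = \En^\eps(0).
\end{equation}

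The counterpart of Lemma~\ref{lem:discrete} for the Allen--Cahn equation reads as follows.

\begin{lemma}
    \label{lem:AC_push}
    Let $u = u^\eps$ solve \eqref{eq:AC}, let $I = [a,b] \in \Int$, and define
    \begin{equation*}
        \Lambda^\pm_\eps(I) = \frac{\eps}{\sigma}\int_a^b\int\bigl((\partial_t u)_\mp\bigr)^2 \,dxdt.
    \end{equation*}
    Then $\Lambda^+_\eps(I) + \Lambda^-_\eps(I) = \En^\eps(a) - \En^\eps(b)$.
    Moreover, let $\abs{v} \leq 1$ and $v + 1 \in H^1(\R^{n+1})$.
    \begin{enumerate}
        \item \label{itm:AC_push_plus}
            If $v \geq u(\cdot,b)$, then there is $v'$ such that
            \begin{equation*}
                v \vee u(\cdot,a) \leq v' \leq v \vee \max_{t \in I}u(\cdot,t), \qquad \Fn_\eps(v') \leq \Fn_\eps(v) + \Lambda^+_\eps(I) + \eps.
            \end{equation*}
        \item \label{itm:AC_push_minus}
            If $v \leq u(\cdot,b)$, then there is $v'$ such that
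            \begin{equation*}
                v \wedge \min_{t \in I}u(\cdot,t) \leq v' \leq v \wedge u(\cdot,a), \qquad \Fn_\eps(v') \leq \Fn_\eps(v) + \Lambda^-_\eps(I) + \eps.
            \end{equation*}
    \end{enumerate}
\end{lemma}

\begin{proof}
    The function $u + 1$ and its derivatives decay exponentially in space, uniformly on $I$.
    The first assertion is thus the usual energy identity.
    Since $W'' \geq -2$, for every $t \in I$ and $\psi \in H^1(\R^{n+1})$ we have
    \begin{equation}
        \label{eq:semiconvex}
        \Fn_\eps(u(\cdot,t)) - \Fn_\eps(u(\cdot,t) - \psi) \leq -\frac{\eps}{\sigma}\int\partial_t u(\cdot,t)\,\psi \,dx + \frac{1}{\sigma\eps}\int\psi^2 \,dx.
    \end{equation}
    Take a subdivision $a = \tau_0 < \dots < \tau_m = b$, and write $u_i = u(\cdot,\tau_i)$.
    To prove \ref{itm:AC_push_plus}, set $v_m = v$ and $v_i = v_{i+1} \vee u_i$.
    Since $v_{i+1} \geq u_{i+1}$, the function $\psi_i = u_i - v_{i+1} \wedge u_i$ satisfies $0 \leq \psi_i \leq (u_{i+1} - u_i)_-$.
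    The identity $\Fn_\eps(f \vee g) + \Fn_\eps(f \wedge g) = \Fn_\eps(f) + \Fn_\eps(g)$ and \eqref{eq:semiconvex} give
    \begin{align*}
        \Fn_\eps(v_i) - \Fn_\eps(v_{i+1}) &= \Fn_\eps(u_i) - \Fn_\eps(u_i - \psi_i) \\
        &\leq \frac{\eps}{\sigma}\int(\partial_t u(\cdot,\tau_i))_-(u_{i+1} - u_i)_- \,dx + \frac{1}{\sigma\eps}\int(u_{i+1} - u_i)^2 \,dx.
    \end{align*}
    Since $u + 1 \in C^1(I;L^2)$, the sum of the right-hand sides tends to $\Lambda^+_\eps(I)$ as the mesh tends to zero, with $\eps$ fixed.
    We may therefore take $v' = v_0$ for a sufficiently fine subdivision.
    For \ref{itm:AC_push_minus}, we set $v_i = v_{i+1} \wedge u_i$ and $\psi_i = u_i - v_{i+1} \vee u_i$.
    Then $0 \leq -\psi_i \leq (u_{i+1} - u_i)_+$, and the same computation applies.
\end{proof}

Passing to the limit in these two lemmas, we arrive at the desired bound.

\begin{proposition}
    \label{prop:dissipation}
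    Let $0 < s < \max w_0$, and consider any of the three approximations starting from $E_s(0)$.
    For the discrete schemes, assume that $P(E_s(0)) < \infty$.
    Put $\bar{\En}(t) = \limsup_{\eps \to 0}\tilde{\En}^\eps(t)$.
    If $I = [a,b] \in \Int$ and $\bar{\En}(a) < \infty$, then
    \begin{equation}
        \label{eq:dissipation}
        \Gamma^+(s,I) + \Gamma^-(s,I) \leq \bar{\En}(a) - \bar{\En}(b).
    \end{equation}
\end{proposition}

\begin{proof}
    For the discrete schemes, define $\Lambda^\pm_\eps([a,b]) = \sum_{k=k(a)}^{k(b)-1}\lambda^\pm_k$.
    In all three cases, $\Lambda^\pm_\eps$ is non-negative and additive under subdivision, and
    \begin{equation}
        \label{eq:dissipation_1}
        \Lambda^+_\eps(I) + \Lambda^-_\eps(I) \leq \tilde{\En}^\eps(a) - \tilde{\En}^\eps(b).
    \end{equation}
    We claim that
    \begin{equation}
        \label{eq:dissipation_2}
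        \gamma^\pm(s,J) \leq \liminf_{\eps \to 0}\Lambda^\pm_\eps(J) \qquad \text{for every $J \in \Int$ with $J \subset I$.}
    \end{equation}
    Summing \eqref{eq:dissipation_2} over subdivisions gives $\Gamma^\pm(s,I) \leq \liminf_{\eps \to 0}\Lambda^\pm_\eps(I)$.
    Together with \eqref{eq:dissipation_1}, evaluated along a sequence realizing $\bar{\En}(b)$, this proves \eqref{eq:dissipation}.
    To verify the claim, write $J = [a',b']$.
    For each sign, we let $\eps \to 0$ along a sequence realizing the lower limit in \eqref{eq:dissipation_2}.

    \emph{The discrete schemes.}
    Let $F \Supset K_s(b')$ be a bounded set of finite perimeter.
    Put $Y = F$ for minimizing movements, and $Y = (F,F)$ for thresholding.
    In both cases $\Gn(Y) \leq P(F)$.
    By Theorem~\ref{thm:phases}, we have $Y \supset X_{k(b')}$ for small $\eps$.
    Applying Lemma~\ref{lem:discrete}~\ref{itm:discrete_plus} for $k = k(b')-1,\dots,k(a')$, we find that
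    \begin{equation*}
        Y' = Y \cup X_{k(a')} \cup \dots \cup X_{k(b')}
    \end{equation*}
    satisfies $\Gn(Y') \leq P(F) + \Lambda^+_\eps(J)$.
    For minimizing movements, let $F_\eps = Y'$.
    For thresholding, let $F_\eps$ be a component of $Y'$ with $P_\eps(F_\eps) \leq \Gn(Y')$, which exists by \eqref{eq:pair_bound}.
    The sets $F_\eps$ lie in a fixed ball.
    By compactness, a subsequence converges in $L^1$ to a set $F'$ with
    \begin{equation*}
        P(F') \leq P(F) + \lim_{\eps \to 0}\Lambda^+_\eps(J).
    \end{equation*}
    Now $F_\eps$ contains $F$ and one of the sets $A_{k(a')-1}$, $A_{k(a')}$.
    It is contained in the union of $F$ and the sets $A_k$ with $k(a') - 1 \leq k \leq k(b')$.
    Hence Theorem~\ref{thm:phases} and the continuity of $w$ give $F \cup E_s(a') \subset F' \subset F \cup K_s(J)$.
    This proves \eqref{eq:dissipation_2} for $\gamma^+$.
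    If instead $F \Subset E_s(b')$, then $Y \subset X_{k(b')}$ for small $\eps$.
    The same argument, with intersections and Lemma~\ref{lem:discrete}~\ref{itm:discrete_minus}, proves \eqref{eq:dissipation_2} for $\gamma^-$.

    \emph{The Allen--Cahn equation.}
    Let $F \Supset K_s(b')$, and assume first that $F$ is a bounded open set with smooth boundary.
    Let $v_\eps$ be the recovery sequence given by Theorem~\ref{thm:gamma}.
    For small $\eps$, the set $\{v_\eps < 1\}$ lies in a fixed closed set $D$ disjoint from $K_s(b')$.
    By Lemma~\ref{lem:decay}~\ref{itm:decay_level},
    \begin{equation*}
        \Fn_\eps(v_\eps \vee u^\eps(\cdot,b')) \leq \Fn_\eps(v_\eps) + \mu^\eps_{b'}(D) \to P(F).
    \end{equation*}
    We apply Lemma~\ref{lem:AC_push}~\ref{itm:AC_push_plus} to $v_\eps \vee u^\eps(\cdot,b')$.
    By Theorem~\ref{thm:gamma}, a subsequence of the resulting functions converges in $L^1_\loc$ to $2\cdot\one_{F'} - 1$, where
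    \begin{equation*}
        P(F') \leq P(F) + \lim_{\eps \to 0}\Lambda^+_\eps(J).
    \end{equation*}
    By Theorem~\ref{thm:phases}, $F'$ satisfies the inclusions in \eqref{eq:push_plus} for the interval $J$.
    If $F \Subset E_s(b')$ is smooth, then $\{v_\eps > -1\}$ lies in a fixed compact subset of $E_s(b')$.
    Applying Lemma~\ref{lem:AC_push}~\ref{itm:AC_push_minus} to $v_\eps \wedge u^\eps(\cdot,b')$, we obtain \eqref{eq:push_minus} in the same way.

    A general $F$ is the $L^1$ limit of smooth sets $F_i$ lying in a fixed ball, with $P(F_i) \to P(F)$.
    These can be taken to be superlevel sets of mollifications of $\one_F$; see \cite[Theorem~13.8]{Mag12}.
    Hence they inherit the condition $F_i \Supset K_s(b')$ or $F_i \Subset E_s(b')$ for large $i$.
    A subsequence of the corresponding sets $F_i'$ converges in $L^1$, and its limit has the required properties.
    This proves \eqref{eq:dissipation_2}.
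\end{proof}

\section{Proof of Theorem~\ref{thm:main}}
\label{sec:proof}

It remains to combine Propositions~\ref{prop:initial_layer}, \ref{prop:reverse}, and \ref{prop:dissipation}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
    Let $\delta_0$ be as in Proposition~\ref{prop:initial_layer}.
    Let $Z$ be the union of $Z_0$ with the set of all $s > 0$ for which $\{w_0 = s\}$ has positive measure in $\R^{n+1}$, or $\{w = s\}$ has positive measure in space-time.
    Then $Z$ is countable and depends only on $w_0$.
    Fix $s \notin Z$ satisfying Assumption~\ref{asm:initial}, and let $\bar{\En}$ be as in Proposition~\ref{prop:dissipation}.
    By \eqref{eq:modified}, $\bar{\En}$ is non-increasing.
    It is finite on $(0,\infty)$, by Assumption~\ref{asm:initial}~\ref{itm:asm_finite} or by Proposition~\ref{prop:initial_layer}.
    By \eqref{eq:lsc}, we have $P(E_s(a)) \leq \bar{\En}(a) < \infty$ for every rational $a > 0$.

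    We first show that
    \begin{equation}
        \label{eq:proof_1}
        \bar{\En}(a) - P(E_s(a)) \to 0 \qquad \text{as $a \searrow 0$ through rational numbers.}
    \end{equation}
    Suppose that Assumption~\ref{asm:initial}~\ref{itm:asm_flat} holds.
    By Theorem~\ref{thm:phases}, the phases at a rational time $a$ converge in $L^1_\loc$ to $E_s(a)$.
    Hence Proposition~\ref{prop:initial_layer} gives $\bar{\En}(a) = P(E_s(a))$ for $a \leq \tau_0R^2$.
    Suppose instead that Assumption~\ref{asm:initial}~\ref{itm:asm_finite} holds.
    Then $\bar{\En}(a) \leq P(E_s(0))$.
    Since $\abs{\{w_0 = s\}} = 0$, the sets $E_s(a)$ converge to $E_s(0)$ in $L^1$, and \eqref{eq:proof_1} follows from the lower semicontinuity of the perimeter.

    Now let $0 < a < t \leq b$ with $a$ and $b$ rational.
    Propositions~\ref{prop:reverse} and \ref{prop:dissipation} yield
    \begin{equation*}
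        P(E_s(a)) \leq P(E_s(t)) + \bar{\En}(a) - \bar{\En}(b).
    \end{equation*}
    Letting $a \searrow 0$ and using \eqref{eq:proof_1}, we obtain $\bar{\En}(b) \leq P(E_s(t))$.
    Almost every $t > 0$ is a continuity point of $\bar{\En}$ and satisfies $\abs{\{w(\cdot,t) = s\}} = 0$.
    For such $t$, we let $b \searrow t$ and use \eqref{eq:lsc} and \eqref{eq:modified} to find
    \begin{equation*}
        \limsup_{\eps \to 0}\En^\eps(t) \leq \bar{\En}(t) \leq P(E_s(t)) \leq \liminf_{\eps \to 0}\En^\eps(t).
    \end{equation*}
    This proves \ref{itm:main_energy}.

    For the Allen--Cahn equation and the same $t$, Theorem~\ref{thm:gamma} shows that every subsequential limit of $\mu^\eps_t$ is at least $\haus^n\lfloor_{\partial^\ast E_s(t)}$.
    By \ref{itm:main_energy}, its total mass is at most $P(E_s(t))$.
    The two measures therefore coincide, which proves \ref{itm:main_measure}.
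\end{proof}

\end{document}
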